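# Boundedness and wall crossing for K-moduli without a volume bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-semistable degenerations of a log bounded family remain log bounded as the boundary coefficients vary arbitrarily, even when the anticanonical volume tends to zero. A lower bound on the α-invariant of the central fibre suffices. It follows that every K-semistable domain is semi-algebraic, and that a log bounded family has only finitely many K-moduli compactifications. This proves the three conjectures of Liu and Zhou on non-proportional wall crossing.

## 1. Introduction

We work over $\mathbb C$. A *couple* $(X;D_1,\dots,D_k)$ is a normal projective variety of dimension $n$ with $k$ effective Weil divisors. For $x\in[0,1]^k$ put
$$\Delta_x=\sum x_jD_j,\qquad L_x=-K_X-\Delta_x .$$
A set $\mathcal S$ of couples is *log bounded* if its members, with the multiplicities of the $D_j$, occur as fibres of one projective family of finite type.

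A *family of couples* is a flat projective morphism $\mathcal X\to C$ to a smooth curve, with normal connected fibres, together with effective Weil divisors $\mathcal D_j$ containing no fibre. It is *log Fano at $x$* if $L_x$ is $\mathbb R$-Cartier on $\mathcal X$ and all fibres are klt log Fano pairs. It is *K-semistable at $x$* if these pairs are also K-semistable.

A *degeneration of $\mathcal S$* is a family over a pointed curve $(C,0)$ whose fibres over $C\setminus 0$ lie in $\mathcal S$. Let $\widehat{\mathcal S}$ be the set of central fibres of those degenerations of $\mathcal S$ that are K-semistable at some $x$.

### Previous results

When the $D_j$ are proportional to $-K_X$, finiteness of K-moduli walls is due to Ascher–DeVleming–Liu [ADL24] and Zhou [Zho23, Zho26].

Liu and Zhou [LZ26] treated the non-proportional case under the assumption $\operatorname{vol}(L_x)\ge\epsilon>0$. This assumption gives boundedness through the theorems of Birkar [Bir21] and Jiang [Jia20]. It excludes the coefficients near which $L_x$ collapses onto a fibration. In [LZ26, §1.5] they make three conjectures in the absence of a volume bound:

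1. the finite chamber decomposition still exists;
2. every K-semistable domain is semi-algebraic;
3. the K-semistable degenerations are log bounded.

Zhou [Zho25] derived the chamber decomposition from the general form of the third conjecture, which he left open.

### New results

Recall that $\alpha(X,\Delta)$ is the infimum of $\operatorname{lct}(X,\Delta;G)$ over effective $G\sim_{\mathbb R}-K_X-\Delta$.

**Theorem A.** *Let $\mathcal S$ be log bounded and let $\alpha_0>0$. There is an integer $N>0$ with the following property. Let $\mathcal X\to C$ be a degeneration of $\mathcal S$ that is log Fano at some $x\in[0,1]^k$, with $\alpha(X_0,\Delta_x|_{X_0})\ge\alpha_0$. Then near $X_0$ there is an effective divisor $B$ such that*
$$(\mathcal X,X_0+B)\text{ is plt},\qquad N(K_{\mathcal X}+B)\sim0 .$$
*The central fibres of all these degenerations form a log bounded set. In particular, $\widehat{\mathcal S}$ is log bounded.*

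**Theorem B.** *Let $\mathcal S$ be log bounded. There is a finite partition of $[0,1]^k$ into semi-algebraic sets, defined over $\mathbb Q$ and homeomorphic to open cubes, on each of which the following are independent of $x$:*

1. *for a couple in $\mathcal S\cup\widehat{\mathcal S}$, whether $(X,\Delta_x)$ is log Fano, whether it is K-semistable, and whether it is K-polystable;*
2. *for a degeneration of $\mathcal S\cup\widehat{\mathcal S}$, whether it is K-semistable at $x$.*

**Corollary C.** *The three conjectures of [LZ26, §1.5] hold. Moreover, as $x$ varies, only finitely many reduced K-moduli stacks and spaces of $\widehat{\mathcal S}$, in the sense of [LZ26, §9.2], occur.*

For $k=1$ there are thus finitely many walls in $[0,1]$, all algebraic, and the K-moduli space stabilizes as $x$ approaches a point of volume zero. This answers the opening question of [Zho25].

Theorem A has no purely numerical analogue. Take the Hirzebruch surface $\mathbb F_e$, let $D$ be the sum of two disjoint sections, and let $1-1/e\le x<1$. The numbers $K^2$, $K\cdot D$ and $D^2$ do not depend on $e$, and the toric formula gives $\alpha(\mathbb F_e,xD)\ge1/3$. Yet these surfaces are unbounded. The proof must therefore use the total space of the degeneration.

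### Outline

We use induction on $n$, and consider a sequence of degenerations with coefficients $x_i\to x_\infty$.

A uniform Izumi inequality for log canonical pairs (§4) reduces us to the case $L_{x_\infty}\not\equiv0$. We then obtain a fibration with bounded base, and a bounded complement all of whose lc centres dominate the base (§5). The fibres inherit an α-bound, so by induction they have klt complements of bounded index (§6).

The main step (§7) shows that these complements are restrictions of global divisors of bounded degree. This is what fails for $\mathbb F_e$. A second use of the Izumi inequality combines the two complements (§8). Theorem B is deduced in §9.

## 2. Results used

We freely use the minimal model program for varieties of Fano type [BCHM10], inversion of adjunction, and standard properties of lc centres and locally stable families [KM98, Kol13, Kol23]. We also use the following results.

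**(T1)** [HMX14, Thm. 1.1] In fixed dimension, log canonical thresholds of divisors with coefficients in a DCC set, with respect to lc pairs with coefficients in a DCC set, satisfy the ACC.

**(T2)** [HLS, Thm. 5.6] Given $d$ and $x\in\mathbb R^k_{\ge0}$, there is a neighbourhood $U$ of $x$ in the smallest rational affine subspace containing $x$ with the following property. If $(Y,\sum x_jG_j)$ is lc of dimension $d$, where the $G_j$ are effective Weil divisors, then $(Y,\sum y_jG_j)$ is lc for all $y\in U$.

**(T3)** [Amb04, Thm. 0.2] Let $(Y,\Gamma)$ be a projective klt pair with $K_Y+\Gamma\sim_{\mathbb Q}0$, and let $Y\to Z$ be a contraction. There are a resolution $\nu:Z'\to Z$ and a sub-klt pair $(Z',B')$ such that $\nu_*B'\ge0$ and $-(K_{Z'}+B')$ is nef. For each prime divisor $E$ over $Z$, its log discrepancy for $(Z',B')$ is the lc threshold of the pullback of $E$, for $(Y,\Gamma)$, over the generic point of $E$.

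**(T4)** [XZ21, Cor. 1.4] At a klt singularity of dimension $z$ and local volume $\widehat{\operatorname{vol}}$, every $\mathbb Q$-Cartier Weil divisor has index at most $z^z/\widehat{\operatorname{vol}}$.

**(T5)** [OX12] A pair with a rational boundary has a log canonical modification. Its exceptional divisors have negative log discrepancy and appear on every log resolution.

**(T6)** [Bir22, Thm. 1.12 and §2.9] Consider connected projective slc pairs $(Y,\Theta)$ of dimension $n$, with divisors $A\ge0$, such that $K_Y+\Theta$ is semiample and defines $Y\to Z$, the divisor $A$ is ample over $Z$, and $(Y,\Theta+\epsilon A)$ is slc for some $\epsilon>0$. Fix a rational DCC set containing the coefficients of $\Theta$ and $A$, the volume of $A$ on general fibres, and the polynomial $s\mapsto(K_Y+\Theta+sA)^n$. Then there is $r$ such that every such $Y$ has a very ample divisor $\Pi$ with
$$\Pi^n\le r,\qquad (K_Y+\Theta+A)\cdot\Pi^{n-1}\le r .$$

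**(T7)** [HX15, Thm. 1.3] Projective klt pairs $(Y,B)$ of fixed dimension with $B$ big and $N(K_Y+B)\sim0$, for fixed $N$, are bounded.

**(T8)** [LZ26, Props. 3.3, 3.5, 4.1] The log Fano domain of a couple is the set of $x$ for which $(X,\Delta_x)$ is log Fano. It is a union of relatively open faces of a rational polytope, and it varies constructibly in families. The same holds for the weak log Fano domain.

**(T9)** [BJ20; LXZ22; LZ24; LZ26, Thm. 2.7] For log Fano pairs with real coefficients, $\alpha\ge\delta/(n+1)$, and $\delta$ is continuous in the coefficients. K-semistability is equivalent to $\delta\ge1$, and to non-negativity of the Futaki invariants of all special test configurations. If $\delta<1$, there is a special test configuration with negative Futaki invariant whose central fibre has the same $\delta$.

We also need an elementary form of the Le Potier–Simpson estimate.

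**Lemma 2.1.** *Let $\mathcal G$ be a torsion-free coherent sheaf of rank $\rho$ on $\mathbb P^z$, with $z\ge1$. Suppose that $H^0(\mathcal G|_\ell(-c-1))=0$ for a general line $\ell$. Then $h^0(\mathcal G(m))\le\rho\binom{m+c+z}{z}$ for $m\ge-c$.*

*Proof.* For $z=1$, split $\mathcal G$ into line bundles. In general $h^0(\mathcal G(m))=0$ for $m<-c$. The restriction to a general hyperplane $H$ is torsion-free, and $h^0(\mathcal G(m))-h^0(\mathcal G(m-1))\le h^0(\mathcal G|_H(m))$. Sum over $m$ and use induction. ∎

## 3. Set-up for Theorem A

We may assume that $\alpha_0\le1$, that $n\ge1$, and that Theorem A holds in dimensions less than $n$.

### 3.1. Models and reductions

We shrink $C$ freely around $0$. Let $t$ be a uniformizer and $X_\eta$ the generic fibre. Put
$$\mathbb K=\mathbb C(C),\qquad\mathbb E=\mathbb C(\mathcal X),\qquad v=\operatorname{ord}_{X_0}.$$
Apart from $X_0$, divisors on $\mathcal X$ are always closures of divisors on $X_\eta$. Since $X_0$ is principal, linear equivalences on $X_\eta$ extend to $\mathcal X$.

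A *model* is a normal variety $\mathcal X'$, projective over $C$, that is isomorphic to $\mathcal X$ in codimension one. For general $M\sim_{\mathbb R}L_x$, the pair $(\mathcal X,X_0+\Delta_x+M)$ is plt and Calabi–Yau with big boundary. Hence every model is of Fano type over $C$, and its central fibre $X_0'$ is normal and of Fano type.

For $g\in\mathbb E^*$, let $\bar g\in\mathbb C(X_0)^*$ be the residue of $t^{-v(g)}g$. Suppose $u_1,\dots,u_n$ are units for $v$ with algebraically independent residues. For a relative form $\omega=g\,du_1\wedge\dots\wedge du_n$, put $\bar\omega=\bar g\,d\bar u_1\wedge\dots\wedge d\bar u_n$. By generic smoothness this does not depend on the $u_j$.

A *CY divisor* is an $\mathbb R$-divisor $B$, not necessarily effective, with $K_{\mathcal X}+B\sim_{\mathbb R}0$. Write
$$B=-\operatorname{div}\omega+\sum c_j\operatorname{div}h_j .\tag{3.1}$$
Its restriction to the central fibre of any model is $-\operatorname{div}\bar\omega+\sum c_j\operatorname{div}\bar h_j$. Thus the log discrepancy $a_B(w)$ of a divisorial valuation $w$ of $\mathbb C(X_0)$ is independent of the model.

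We call $B$ *lc* if $a_B\ge0$, and *klt* if $a_B>0$. An *lc place of $B$* is a $w$ with $a_B(w)=0$. If $B$ is effective, then $B$ is lc (resp. klt) exactly when $(\mathcal X',X_0'+B)$ is lc (resp. plt). For $\Xi=\sum b_j\operatorname{div}g_j$, put $w(\Xi)=\sum b_jw(\bar g_j)$. Then $a_{B+\Xi}(w)=a_B(w)-w(\Xi)$.

Let $0\le G\sim_{\mathbb R}L_x$. The α-bound shows that $\Delta_x+\alpha_0G+(1-\alpha_0)M$ is an lc CY divisor for general $M$. Therefore, on every model on which $L_x$ is $\mathbb R$-Cartier,
$$(\mathcal X',X_0'+\Delta_x+\alpha_0G)\ \text{ is lc}.\tag{3.2}$$

Every effective divisor on $X_0$ that is $\mathbb R$-linearly equivalent to $L_x|_{X_0}$ is the restriction of such a $G$. For rational data this follows from Serre vanishing. The real case follows by taking convex combinations.

### 3.2. Sequences

For the first assertion of Theorem A, it suffices to show that every sequence $(\mathcal X_i,x_i)$ satisfying the hypotheses has a subsequence for which one $N$ works. We pass to subsequences freely and usually omit the index $i$.

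We may also make finite base changes of $C_i$. Indeed, the assertion says that the image of
$$H^0(\mathcal X,-NK_{\mathcal X})\to H^0(X_0,-NK_{X_0})$$
contains a section whose divisor $\Lambda$ makes $(X_0,\Lambda/N)$ klt. This image is unchanged by base change.

Let $\mathfrak X\to T$ be a family containing $\mathcal S$. Isom schemes have countably many components. So after base change, the generic fibre of $\mathcal X_i$, with its divisors, is pulled back along a map $\gamma_i:\operatorname{Spec}\mathbb C(C_i)\to T$. By Noetherianity we may assume that $T$ is irreducible, and that each proper closed subset contains the image of only finitely many $\gamma_i$.

We may therefore replace $T$ by any variety that is dominant and generically finite over it. By (T8), we may assume all fibres have the same log Fano domain. Its closure is a rational polytope $Q$. The geometric generic fibre $\mathbf X$ of $\mathfrak X\to T$ is of Fano type.

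Any finite collection of divisors, functions or morphisms on $\mathbf X$ spreads out. For $i\gg0$ it gives objects on $X_\eta$ with the same intersection numbers and the same dimensions of spaces of sections. We call such objects *fixed*. A fixed number is one independent of $i$.

Fix a very ample divisor $P$ on $\mathbf X$, and use it to measure degrees on $X_\eta$. The degree of a rational function is the degree of its zero divisor. A sequence of functions is *bounded* if their degrees are bounded. Equivalently, they are ratios of sections of a fixed multiple of $P$.

A sequence of CY divisors is *bounded* if it has the form (3.1) with $\omega$ and the $c_j$ fixed and the $h_j$ bounded. The letter $\kappa$ denotes fixed positive constants, which may change from line to line.

## 4. A uniform Izumi inequality

Throughout this section, $B$ is a bounded lc CY divisor, written as in (3.1).

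**Proposition 4.1.**

1. *There are bounded functions $f_1,\dots,f_n$ whose reductions are algebraically independent.*
2. *There is a bounded sequence of smooth polarized varieties $V$, birational to $X_0$, such that $\deg_V\bar g\le\kappa\deg g$ for all $g\in\mathbb E^*$.*
3. *We may arrange that the crepant transform of $B|_{X_0}$ on $V$ has snc support of bounded degree and coefficients in a fixed finite set. We may also arrange that the reductions of any given bounded tuple of functions define a morphism from $V$ to projective space.*

*Proof.* Let $z=(z_1,\dots,z_n)$ be a bounded transcendence basis of $\mathbb E/\mathbb K$. By Bézout's theorem, $[\mathbb E:\mathbb K(z)]$ is bounded. Moreover, the irreducible equation $\Phi(z,g)=0$ of any $g\in\mathbb E$ satisfies
$$\deg_z\Phi\le\kappa\deg g.\tag{4.1}$$
To see this, intersect a general level set of $g$ with the preimage of a general line in $\mathbb A^n$.

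*(1)* Using a discriminant and the equations (4.1), choose a nonzero polynomial $f\in\mathbb K[z]$ of bounded degree with two properties. First, the normalization of $\mathbb A^n_{\mathbb K}\setminus\{f=0\}$ in $\mathbb E$ is finite étale over it. Second, the $h_j$ and $\omega/(dz_1\wedge\dots\wedge dz_n)$ are units on this normalization. Put $\mathbb F=\mathbb K(z_1,\dots,z_{n-1})$.

*Claim: $\bar f$ is transcendental over the residue field $\bar{\mathbb F}$.*

The field $\bar{\mathbb F}$ has transcendence degree at most $n-1$ over $\mathbb C$. So some element of $\mathbb F(z_n)$ has reduction transcendental over $\bar{\mathbb F}$. Factor this element into linear factors over a finite extension $\mathbb F'$ of $\mathbb F$, and extend $v$ to a compositum $\mathbb E'=\mathbb E\mathbb F'$.

Adjoin a sufficiently divisible root of $t$ to $\mathbb F'$. By Abhyankar's lemma, we may assume that this root is a uniformizer for every extension of $v|_{\mathbb F'(z_n)}$ to $\mathbb E'$. One of the linear factors then gives a unit $\zeta=(z_n-a)/t^q$, with $a\in\mathbb F'$ and $q\in\mathbb Q$, whose residue is transcendental over $\bar{\mathbb F}'$. Thus $v$ is the Gauss valuation on $\mathbb F'(\zeta)$.

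Let $O'$ be the valuation ring of $\mathbb F'$, and scale $f$ so that $v(f)=0$. If the claim fails, then $f\in O'[\zeta]$ reduces to a nonzero constant. Hence the special fibre of $\operatorname{Spec}O'[\zeta,1/f]$ is the whole affine line.

The normalization of this scheme in $\mathbb E'$ is étale in codimension one, so it is étale by purity. The affine line is geometrically simply connected. Therefore the component of the special fibre corresponding to $v$ is $\mathbb A^1_\Bbbk$, with coordinate $\bar\zeta$, for a finite extension $\Bbbk/\bar{\mathbb F}'$. This component is disjoint from the others, so units on the generic fibre reduce to elements of $\Bbbk^*$. It follows that
$$\bar h_j\in\Bbbk^*,\qquad\bar\omega=\omega'\wedge d\bar\zeta\quad\text{with }\omega'\in\Omega^{n-1}_{\Bbbk/\mathbb C}.$$
So the divisor $\bar\zeta=\infty$ has log discrepancy $-1$. By the ramification formula, its restriction to $\mathbb C(X_0)$ has $a_B<0$. This contradiction proves the claim.

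Now replace $z$ by $(f,z_1,\dots,z_{n-1})$ and repeat. Each new function has reduction transcendental over the reductions of the earlier ones. After $n$ steps we obtain (1).

*(2) and (3).* Scale $\mathbf f=(f_1,\dots,f_n)$ so that $v(f_j)=0$. We may assume that $e=[\mathbb E:\mathbb K(\mathbf f)]$ is fixed. Let $\mathcal U\to\mathbb P^n_C$ be the normalization in $\mathbb E$. After base change its central fibre $U_0$ is reduced, and one component is birational to $X_0$.

There is a bounded primitive element of $\mathbb E/\mathbb K(\mathbf f)$ that is integral over $\mathbb K[\mathbf f]$. Its powers show that, for a fixed $b$ and all $m\ge b$,
$$\dim H^0(\mathcal U,\mathcal O(m))/t=h^0(\mathcal U_\eta,\mathcal O(m))\ge e\binom{m-b+n}{n}.$$
The space on the left embeds in $H^0(U_0^\nu,\mathcal O(m))$, where $\nu$ denotes normalization. If its span over $\mathbb C(\bar{\mathbf f})$ had dimension less than $e$, Lemma 2.1 with $c=0$ would bound its dimension by $(e-1)\binom{m+n}{n}$. This is impossible for a fixed large $m$. Hence $\mathbb C(X_0)=\mathbb C(\bar f_0,\bar{\mathbf f})$ for some bounded $f_0$.

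Let $v(g)=0$. Scale the equation of $g$ over $\mathbb K[\mathbf f]$ by a power of $t$ and reduce it. This gives a nonzero relation $\bar\Phi(\bar{\mathbf f},\bar g)=0$ that still satisfies (4.1). For $g=f_0$, it shows that $X_0$ is birational to a hypersurface of bounded degree.

Resolve these hypersurfaces in families, making $\bar{\mathbf f}$ a morphism $V\to\mathbb P^n$. The poles of $\bar g$ on $V$ are bounded by the pullback of the leading coefficient of $\bar\Phi$, homogenized in degree $\deg_{\mathbf f}\bar\Phi$. This gives (2), and the argument also applies on any higher bounded model.

In particular, the divisors of the $\bar h_j$ and of $\bar\omega=\overline{\omega/d\mathbf f}\;d\bar{\mathbf f}$ have bounded degree. A further resolution in families gives (3). ∎

The next inequality is in the spirit of [BFJ14]. The divisor $\Xi$ in it is not assumed to lie in a bounded family. We write $\Xi^+$ for its positive part.

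**Proposition 4.2.** *There is a fixed $\kappa$ with the following property. Let $\Xi\sim_{\mathbb R}0$ satisfy $w'(\Xi)\le0$ for every lc place $w'$ of $B$. Then for all divisorial valuations $w$ of $\mathbb C(X_0)$,*
$$w(\Xi)\le\kappa\,\deg(\Xi^+)\,a_B(w).$$
*In particular, $B+s\Xi$ is lc whenever $s\ge0$ and $s\kappa\deg\Xi^+\le1$.*

*Proof.* Let $\Theta$ be the crepant transform of $B|_{X_0}$ on $V$, and let $S=\Theta^{=1}$. The other coefficients of $\Theta$ are at most $1-\epsilon$ for a fixed $\epsilon\in(0,1)$. Since the support is snc, the log discrepancy $a_S$ of $(V,S)$ satisfies $\epsilon a_S\le a_B$.

Let $w=\operatorname{ord}_E$, and let $q$ be a general closed point of its centre on $V$. Choose étale coordinates $u_1,\dots,u_n$ near $q$ with $S=\{u_1\cdots u_r=0\}$. Since $(V,S)$ is bounded, we can choose them of bounded degree.

Let $w'$ be the monomial valuation in $u_1,\dots,u_r$ with weights $w(u_1),\dots,w(u_r)$. It is an lc place of $B$, or it is trivial. The function $\phi=w-w'$ is additive on $\mathbb C(V)^*$ and non-negative on $\mathcal O_{V,q}\setminus0$.

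Put $\partial_j=u_j\,\partial/\partial u_j$ for $j\le r$, and $\partial_j=\partial/\partial u_j$ for $j>r$. At the generic point of $E$, the pullback of $\Omega_V(\log S)$ has colength $a_S(w)$ in $\Omega(\log E)$. By Cramer's rule, for every rational function $\psi$,
$$w(\partial_j\psi)\ge w(\psi)-a_S(w).$$
The same inequality holds for the operators $\partial_j-l$ with $l\in\mathbb Z$.

Let $\Psi(u)$ be a nonzero polynomial of degree at most $d$. Applying at most $rd$ operators $\partial_j-l$, with $j\le r$, isolates any one of its terms $c_\mu(u_{r+1},\dots,u_n)\,u_1^{\mu_1}\cdots u_r^{\mu_r}$. At most $d$ further derivatives turn $c_\mu$ into a nonzero constant. Hence
$$\phi(\Psi)\le(n+1)\,d\,a_S(w).$$

Now let $g\in\mathbb E^*$, and let $\gamma$ be a local equation at $q$ of the zero divisor of $\bar g$. Projecting this divisor by $u$ gives a polynomial $\Psi$ of degree at most $\kappa\deg g$ such that $\gamma$ divides $\Psi(u)$ in $\mathcal O_{V,q}$. Thus $\phi(\bar g)\le\phi(\gamma)\le\phi(\Psi)$.

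We have proved that
$$w(\Xi)-w'(\Xi)\le\kappa\deg(\Xi^+)\,a_B(w)$$
for principal $\Xi$. The valuation $w'$ does not depend on $\Xi$, so the inequality extends to all $\Xi\sim_{\mathbb R}0$ by homogeneity and continuity. Finally, $w'(\Xi)\le0$ by assumption. ∎

## 5. The limiting fibration

Assume that $x_i\to x_\infty\in Q$. Then $x_i\ge(1-\epsilon_i)x_\infty$ coordinatewise, with $\epsilon_i\to0$. So (T1) gives the following for each fixed $b\ge0$.

**(ACC)** *For $i\gg0$, let $\mathcal X'$ be a $\mathbb Q$-factorial model and $G$ an effective Weil divisor. If $(\mathcal X',X_0'+\Delta_{x_i}+bG)$ is lc, then so is $(\mathcal X',X_0'+\Delta_{x_\infty}+bG)$.*

**Lemma 5.1.** *After changing the $x_i$ and halving $\alpha_0$, we may assume that the $x_i$ are rational and that $L_{x_\infty}\not\equiv0$ on $\mathbf X$.*

*Proof.* Suppose $L_{x_\infty}\equiv0$. Since $\mathbf X$ is of Fano type, $B=\Delta_{x_\infty}$ is a bounded CY divisor. It is lc by (ACC). Put $\tau_i=\|x_i-x_\infty\|_\infty>0$.

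For $0\le G\sim_{\mathbb R}L_{x_i}$ and general $M\sim_{\mathbb R}L_{x_i}$, put
$$\Xi=\Delta_{x_i}+\alpha_0G+(1-\alpha_0)M-B .$$
Then $B+\Xi$ is lc and $\deg\Xi^+\le\kappa\tau_i$. By Proposition 4.2, $B+(s/\tau_i)\Xi$ is lc for a fixed small $s>0$ that is independent of $G$.

Put $x_i'=x_\infty+(s/\tau_i)(x_i-x_\infty)$. For small $s$ this lies in $[0,1]^k$, and $L_{x_i'}\sim_{\mathbb R}(s/\tau_i)L_{x_i}$. We have shown that $(X_0,\Delta_{x_i'}|_{X_0}+\alpha_0G_0)$ is lc for all effective $G_0\sim_{\mathbb R}L_{x_i'}|_{X_0}$. So $(X_0,\Delta_{x_i'}|_{X_0})$ is klt and log Fano, with $\alpha\ge\alpha_0$. Replace $x_i$ by $x_i'$.

Coordinates that were constant in $i$ remain constant. Along a subsequence, a coordinate realizing $\tau_i$ becomes constant as well. If all coordinates are constant, then $L_{x_\infty}$ is ample. So after at most $k$ repetitions we have $L_{x_\infty}\not\equiv0$.

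Finally, move each $x_i$ to a rational point of the smallest rational affine subspace containing it. If the moves are small enough, the limit is unchanged and $\alpha\ge\alpha_0/2$. ∎

We use the same letter $H$ for a divisor on a base and for its pullbacks.

**Proposition 5.2.** *There are a fixed contraction $\mathbf X\to\mathbf Z$ with $z=\dim\mathbf Z\ge1$ and a fixed very ample class $H$ on $\mathbf Z$ with the following property. The contraction $X_\eta\to Z_\eta$ extends to a contraction $\pi:\mathcal X'\to\mathcal Z$ over $C$, where $\mathcal X'$ is a model with generic fibre $X_\eta$, such that:*

1. *$H$ is Cartier and very ample on $\mathcal Z/C$, and $X_0'\to Z_0$ is a contraction of normal varieties;*
2. *$L_x$ is ample over $\mathcal Z$, and $L_x-\beta H$ is nef on $X_\eta$ for a fixed $\beta>0$;*
3. *for a fixed rational $y$, a fixed integer $N_0\ge2$ and a general member $H$ of its linear system, $B=\Delta_y+\frac1{N_0}H$ is a bounded lc CY divisor with $N_0(K+B)\sim0$;*
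4. *every lc place of $B$ is trivial on $\mathbb C(Z_0)$, and every lc centre of $(\mathcal X',X_0'+B)$ contained in $X_0'$ dominates $Z_0$.*

*Proof.* **Step 1: construction.** By (ACC) and (T2), there is a fixed neighbourhood $U$ of $x_\infty$, in the smallest rational affine subspace containing it, such that $(\mathcal X',X'_0+\Delta_y)$ is lc for all $y\in U$ and all $\mathbb Q$-factorial models $\mathcal X'$.

Choose a rational $y\in U$ close to $x_\infty$. It lies in the same relatively open face of $Q$ as $x_\infty$, and $L_y\not\equiv0$. The nef divisor $L_y$ is semiample. Let $\mathbf X\to\mathbf Z$ be its contraction. Choose $N_0\ge2$ and a very ample $H$ with $N_0y$ integral and $N_0L_y\sim H$.

For a fixed small rational $c>0$ and $i\gg0$, we have $x_i\in cy+(1-c)Q$, as one checks on each inequality defining $Q$. Put $\beta=c/N_0$. Then $L_x-\beta H$ is nef, and hence semiample, on $X_\eta$. By (3.2), on every $\mathbb Q$-factorial model,
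$$(\mathcal X',X_0'+\Delta_x+\alpha_0\beta G)\ \text{ is lc for all }0\le G\sim_{\mathbb Q}H.\tag{5.1}$$

Run an $L_y$-MMP over $C$ on a small $\mathbb Q$-factorialization $\mathcal X^q$ of $\mathcal X$. It is an isomorphism on the generic fibre and contracts no divisor. It ends with a model $\mathcal X^m$ and a contraction $\pi:\mathcal X^m\to\mathcal Z$.

Since $R^1\pi_*\mathcal O=0$, the map $X_0^m\to Z_0$ is a contraction, and $Z_0$ is normal. The closure of $H$ is an ample $\mathbb Q$-Cartier Weil divisor on $\mathcal Z$. Its restriction to $Z_0$ is integral, because $\mathcal Z$ is smooth at the smooth points of $Z_0$.

**Step 2: the index of $H$.** Choose a general $M\sim_{\mathbb Q}L_x$ such that $(\mathcal X^q,X^q_0+\Delta_x+2M)$ is plt. Put $\Gamma=\Delta_x+M$ and $\beta'=\alpha_0\beta/2$. Averaging with (5.1) shows that $(\mathcal X^q,X_0^q+\Gamma+\beta'G)$ is plt.

Our MMP is also an MMP for this pair. Effective divisors $G_0\sim_{\mathbb Q}H$ on $Z_0$ lift to $\mathcal Z$. Hence $(X_0^m,\Gamma|_{X^m_0}+\beta'\pi^*G_0)$ is klt for all such $G_0$.

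Apply (T3) to $(X_0^m,\Gamma|_{X_0^m})\to Z_0$. The log discrepancies of the resulting pair satisfy $a_{Z',B'}(E)\ge\beta'\operatorname{ord}_EG_0$. Since $\nu^*H-K_{Z'}-B'$ is nef and big, it is $\mathbb Q$-linearly equivalent to some $M'\ge0$ with $(Z',B'+2M')$ sub-klt. Put $\Delta_Z=\nu_*(B'+M')$. Then $(Z_0,\Delta_Z)$ is klt, and
$$K_{Z_0}+\Delta_Z\sim_{\mathbb Q}H,\qquad a_{Z_0,\Delta_Z}(E)\ge\tfrac12a_{Z',B'}(E)\ge\tfrac{\beta'}2\operatorname{ord}_EG_0 .$$

We now argue as in [BJ20]. Let $u$ be a divisorial valuation centred at a closed point of $Z_0$, with log discrepancy $a(u)$. Then $H^0(Z_0,mH)$ injects into the quotient of the local ring by the ideal $\{u>2ma(u)/\beta'\}$. Hence $a(u)^z\operatorname{vol}(u)\ge(\beta'/2)^zH^z$. So the local volumes of $(Z_0,\Delta_Z)$ are bounded below.

By (T4), a fixed multiple of $H$ is Cartier on $Z_0$. By effective base point freeness [Kol93] and Kawamata–Viehweg vanishing, a further fixed multiple is very ample and has no higher cohomology. Sheaves of $\mathbb Q$-Cartier Weil divisors on $\mathcal Z$ are Cohen–Macaulay [KM98, Cor. 5.25]. So this multiple is Cartier and very ample on $\mathcal Z$ near $Z_0$. Replace $H$ by it, and rescale $N_0$ and $\beta$ accordingly. Bertini's theorem now gives (3).

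**Step 3: lc centres.** Let $w$ be an lc place of $B$. Since $H$ is general and $N_0\ge2$, it is an lc place of $(X_0^m,\Delta_y)$. Its log discrepancy is an affine function of the coefficients that is non-negative on $U$ and zero at $y$. Hence $w$ is also an lc place of $(X_0^m,\Delta_{x_\infty})$.

By Proposition 4.1, the centre of $w$ is a stratum of a bounded snc divisor on $V$, and we may assume that $V\to Z_0$ is a morphism of bounded degree. So the centre of $w$ on $Z_0$ has bounded degree.

Suppose this centre is not $Z_0$. Then it lies in some $G\in|bH|$, with $b$ fixed, that does not contain $Z_0$. By (5.1) and (ACC), the pair
$$\Big(\mathcal X^m,\;X_0^m+\Delta_{x_\infty}+\frac{\alpha_0\beta}{b}\,G\Big)$$
is lc for $i\gg0$. This contradicts $w(G)>0$. So $w$ is trivial on $\mathbb C(Z_0)$.

It follows that for every effective Cartier divisor $G$ on $\mathcal Z$ not containing $Z_0$, the pair $(X_0^m,(B+\epsilon G)|_{X_0^m})$ is lc for small $\epsilon>0$. By inversion of adjunction, no lc centre of $(\mathcal X^m,X_0^m+B)$ contained in $X_0^m$ maps into $G$. This proves (4) on $\mathcal X^m$.

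Finally, let $\mathcal X'$ be the ample model of $L_x$ on $\mathcal X^m$ over $\mathcal Z$. It satisfies (2). The other assertions carry over to it, since they are invariant under change of model over $\mathcal Z$. ∎

If $z=n$, then (4) says that $B$ is klt, and the first assertion of Theorem A follows. From now on, assume $f:=n-z\ge1$. Put $d=H^z$, the degree of $\mathbf Z$.

## 6. The fibres

For $p\in Z_0$, let $F=\pi^{-1}(p)\subset X_0'$. For general $p$, the pair $(F,\Delta_x|_F)$ is log Fano. Put $L_F=L_x|_F$.

**Lemma 6.1.** *For very general $p$, we have $\alpha(F,\Delta_x|_F)\ge\alpha_1$ for a fixed $\alpha_1>0$.*

*Proof.* It suffices to treat the geometric generic fibre of $X_0'\to Z_0$. Let $E$ be a prime divisor over it, with log discrepancy $a$.

Spread $E$ out, on a fibrewise log resolution, over a smooth variety $Z'$ that is étale over $Z_0$. Let $t_1,\dots,t_z$ be local parameters at a very general point $p'\in Z'$. Let $u$ be the monomial valuation with weight $1$ on $E$ and weight $a$ on each $t_j$. Its log discrepancy is $(z+1)a$.

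Put $\lambda=(z+1)a/\alpha_0$, and let $m$ be sufficiently divisible. By (3.2), every nonzero element of
$$H^0(\mathcal X',mL_x)/t\ \subset\ H^0(X_0',mL_x)$$
has $u$-order at most $m\lambda$.

Let $\mathcal G_m$ be the direct image of $\mathcal O(mL_x)$ on $Z'$. Let $\mathcal G'_m$ be the subsheaf of sections vanishing to order greater than $m\lambda$ along $E$. The space above therefore injects into
$$\mathcal G_m\big/\big(\mathcal G_m'+\mathfrak m_{p'}^{\lfloor m\lambda/a\rfloor+1}\mathcal G_m\big).$$
The sheaf $\mathcal G_m/\mathcal G'_m$ is free at $p'$. Comparing dimensions and letting $m\to\infty$ gives
$$L_x^n\cdot X_\eta\le\binom nz\Big(\frac{z+1}{\alpha_0}\Big)^z\big(\operatorname{vol}(L_F)-\operatorname{vol}(L_F-\lambda E)\big).$$

On the other hand, Proposition 5.2(2) gives $L_x^n\cdot X_\eta\ge\beta^zd\operatorname{vol}(L_F)$. So for a fixed $\theta\in(0,1)$,
$$\operatorname{vol}(L_F-\lambda E)\le(1-\theta)\operatorname{vol}(L_F).$$

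Suppose $L_F-\tau E$ is pseudo-effective with $\tau>\lambda$. Then the left side is at least $(1-\lambda/\tau)^f\operatorname{vol}(L_F)$, which forces $\tau\le f\lambda/\theta$. So we can take $\alpha_1=\theta\alpha_0/(f(z+1))$. ∎

**Proposition 6.2.** *There is a fixed $N$ such that, for very general $p\in Z_0$, the image of*
$$\pi_*\mathcal O_{\mathcal X'}(-NK)\otimes\mathbb C(p)\longrightarrow H^0(F,-NK_F)$$
*contains a section whose divisor $\Lambda_F$ makes $(F,\Lambda_F/N)$ klt.*

*Proof.* Let $C'\subset\mathcal Z$ be a general curve through $p$, transversal to $Z_0$. Near $p$, the family $\mathcal F=\mathcal X'\times_{\mathcal Z}C'\to C'$ is log Fano at $x$. Its other fibres belong to a log bounded set, because $\mathbf X\to\mathbf Z$ is fixed.

By Lemma 6.1 and the induction hypothesis, there is a fixed $N$ such that the image $I$ of $H^0(\mathcal F,-NK_{\mathcal F})$ in $H^0(F,-NK_F)$ contains a section of the required kind.

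It remains to compare the two images. Put $\mathcal E=\pi_*\mathcal O(-NK)$. Since $p$ is very general, the general fibre of $\mathcal F$ has $h^0(-NK)=\operatorname{rk}\mathcal E$. So $\dim I=\operatorname{rk}\mathcal E$. Also $\mathcal E/t\mathcal E$ is a subsheaf of $\pi_*\mathcal O_{X_0'}(-NK)$. By generic base change on $Z_0$, the map $\mathcal E\otimes\mathbb C(p)\to I$ is injective. It is therefore bijective. ∎

## 7. Generation in bounded degree

**Proposition 7.1.** *Let $L$ be a fixed Weil divisor. After passing to a subsequence, there is a fixed $m_0$ such that $H^0(\mathcal X',L+m_0H)$ generates $\pi_*\mathcal O_{\mathcal X'}(L+m_0H)$ at the generic point of $Z_0$.*

*Proof.* Put
$$R_m=H^0(\mathcal X',L+mH)/t\ \subset\ \mathbb C(X_0).$$
These spaces increase with $m$. Let $\rho$ be the rank of $\pi_*\mathcal O(L)$, which is fixed. Let $\rho_i(m)\le\rho$ be the dimension of the $\mathbb C(Z_0)$-span of $R_m$.

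Pass to a diagonal subsequence so that, for each $m$, the number $\rho_i(m)$ equals some $\rho(m)$ for $i\gg0$. Choose $m_0$ at which $\rho(m)$ attains its maximum $\rho'$. By Nakayama's lemma, it suffices to prove that $\rho'=\rho$.

**Step 1: a stable model.** We use the construction of polarized Calabi–Yau limits [KX20], relative to $\mathcal Z$.

Choose a fixed multiple $A$ of $P$ such that $A-L-m_0H$ is linearly equivalent to an effective divisor, and such that the functions of Proposition 4.1(1) are ratios of sections of $A$. The sections of $A$ on $\mathcal X'$ then define a generically finite rational map on $X_0'$.

Replace $\mathcal X'$ by a small $\mathbb Q$-factorialization. Take a log resolution $\widetilde{\mathcal X}$ of $(\mathcal X',X_0'+B)$ and of the linear system $|A|$. Let $A$ now denote a general member of that system, and let $\widetilde A$ be its strict transform. Then
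$$H^0(\widetilde{\mathcal X},\widetilde A)=H^0(\mathcal X',A).\tag{7.1}$$

Take a small rational $\epsilon>0$, which may depend on $i$. Let $\mathcal X^1$ be the lc modification of $(\mathcal X',X_0'+B+\epsilon A)$. By (T5), its exceptional divisors lie among the finitely many exceptional divisors of $\widetilde{\mathcal X}$. So for small $\epsilon$ they are lc places of $(\mathcal X',X_0'+B)$. In particular, $\mathcal X^1$ is of Fano type over $C$, and the strict transform of $A$ is $\mathbb Q$-Cartier.

Let $\mathcal Y\to\mathcal Z$ be the relative ample model of this strict transform. After a base change and normalization, its central fibre $Y_0$ is reduced. It has the following properties.

* Its generic fibre is $X_\eta$. The pair $(\mathcal Y,Y_0+B_{\mathcal Y}+\epsilon A_{\mathcal Y})$ is lc, and $A_{\mathcal Y}$ is ample over $\mathcal Z$.
* The pair $(\mathcal Y,Y_0+B_{\mathcal Y})$ is crepant birational to $(\mathcal X',X_0'+B)$. So its lc centres contained in $Y_0$ dominate $Z_0$, by Proposition 5.2(4).
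* We have $H^0(\mathcal Y,A_{\mathcal Y})=H^0(\mathcal X',A)$, by (7.1).
* The divisor $X_0'$ is not contracted, since these sections are generically finite on it. Let $W$ be the corresponding component of $Y_0$.

Add half of a general member of $|2H|$ to $B_{\mathcal Y}|_{Y_0}$. We obtain an slc pair $(Y_0,\Theta)$ with $K_{Y_0}+\Theta\sim_{\mathbb Q}H$. Its associated contraction is $Y_0\to Z_0$, since the fibres are connected, every component dominates $Z_0$, and $Z_0$ is normal.

The coefficients of $\Theta$ and of $A_{\mathcal Y}|_{Y_0}$ lie in $\frac1{2N_0}\mathbb Z_{\ge0}$. The polynomial $(H+sA)^n$ and the fibre volume $A^fH^z/d$ can be computed on $X_\eta$, so they are fixed. By (T6), there is a very ample divisor $\Pi$ on $Y_0$ with
$$(H+A_{\mathcal Y}|_{Y_0})\cdot\Pi^{n-1}\le r,\tag{7.2}$$
where $r$ is a fixed integer.

**Step 2: comparison of sections.** Let $A_W$ be the pullback of $A_{\mathcal Y}$ to the normalization $W^\nu$. Multiplication by one function of $v$-order zero embeds $H^0(\mathcal X',L+(m_0+m)H)$ in $H^0(\mathcal X',A+mH)$ for all $m\ge0$. We use this identification for the spaces $R_{m_0+m}$. In particular, $R_{m_0}\subset H^0(W^\nu,A_W)$.

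Fix $m\ge0$, and take $i$ so large that $\rho_i(m_0+m)=\rho_i(m_0)=\rho'$. We claim that
$$R_{m_0+m}\subset H^0(W^\nu,A_W+mH).\tag{7.3}$$
Let $\bar s\ne0$ be an element of the left side, the residue of a section $s$. We check the pole condition along each prime divisor $E\subset W^\nu$.

Suppose $E$ dominates $Z_0$. The function $\bar s$ is a $\mathbb C(Z_0)$-linear combination of elements of $R_{m_0}$. The nonzero coefficients are units along $E$, so the condition holds.

Suppose $E$ does not dominate $Z_0$. The intersection of $W$ with any other component of $Y_0$ is a union of lc centres, each of which dominates $Z_0$. So the image of $E$, which is a divisor in $W$, lies on no other component. The $\mathbb Q$-Cartier divisor $\operatorname{div}_{\mathcal Y}(s)+A_{\mathcal Y}+mH$ is effective away from the other components and does not contain $W$. Its pullback to $W^\nu$ is therefore effective along $E$. This proves (7.3).

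**Step 3: counting.** Compose $W^\nu\to Z_0$ with a finite linear projection $Z_0\to\mathbb P^z$ of degree $d$, and call the composite $q$. Let $\mathcal G\subset q_*\mathcal O(A_W)$ be the subsheaf of sections lying in the $\mathbb C(Z_0)$-span of $R_{m_0}$. It is torsion-free of rank $\rho'd$. By (7.3), $R_{m_0+m}\subset H^0(\mathcal G(m))$.

For a general line $\ell$, the variety $q^{-1}(\ell)$ is normal and irreducible of dimension $f+1$. A nonzero section of $\mathcal G|_\ell(-c)$, with $c>0$, gives a nonzero section of $A_W-cH$ on it. Intersecting with $\Pi^f$ gives
$$c\le c\,(H^z\cdot\Pi^f\cdot W)\le A_W\cdot H^{z-1}\cdot\Pi^f\le r^z .$$
The last step is Bézout's inequality in the embedding given by $\Pi$. By (7.2), the divisor $A_W$ and general members of $|H|$ have degree at most $r$. The intersection of each component of $A_W$ with $z-1$ such members is generically reduced, by Bertini's theorem.

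Now apply Lemma 2.1. For each $m$, taking $i\gg0$, we obtain
$$h^0(\mathbf X,L+(m_0+m)H)=\dim R_{m_0+m}\le\rho'd\binom{m+r^z+z}{z}.$$
The outer terms do not depend on $i$. As $m\to\infty$, the left side is $\rho\,d\,m^z/z!+O(m^{z-1})$. Hence $\rho'=\rho$. ∎

## 8. Proof of Theorem A

Take $N$ from Proposition 6.2, and apply Proposition 7.1 to $L=-NK$. We obtain
$$\Lambda\in|-NK_{\mathcal X'}+m_0H|$$
such that $(F,\frac1N\Lambda|_F)$ is klt for a very general fibre $F$ of $X_0'\to Z_0$. By inversion of adjunction, $(X_0',\frac1N\Lambda|_{X_0'})$ is klt over a dense open subset of $Z_0$.

Put $B^\sharp=\frac1N(\Lambda-m_0H)$ and $\Xi=B^\sharp-B$. Then $B^\sharp$ is a CY divisor, and $\deg\Xi^+$ is bounded. Every lc place $w$ of $B$ is trivial on $\mathbb C(Z_0)$, so
$$w(\Xi)=-a_{B^\sharp}(w)<0 .$$

Choose a fixed rational $s>0$ with $s\kappa\deg\Xi^+<1$, where $\kappa$ is the constant of Proposition 4.2. Then $B+s\Xi$ is klt. Indeed, Proposition 4.2 handles the valuations with $a_B>0$, and the last display handles the lc places. For $s$ small enough,
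$$B+s\Xi=(1-s)\Delta_y+\frac sN\Lambda+\Big(\frac{1-s}{N_0}-\frac{sm_0}N\Big)H$$
is effective. A fixed multiple of $K+B+s\Xi$ is linearly trivial. This proves the first assertion.

The complement just constructed restricts to a klt complement of fixed index on the central fibre of *every* model. By (T7), all these central fibres are bounded.

The divisor $-K_{\mathbf X}$ is big. So for a fixed $b$, each $-bK_{\mathbf X}-D_j$ is linearly equivalent to an effective divisor. The same then holds on the central fibre of every model, which bounds the degrees of the restrictions of the $\mathcal D_j$. Thus every sequence of these couples has a log bounded subsequence, and so the whole set is log bounded.

By (T9), the case $\alpha_0=1/(n+1)$ covers $\widehat{\mathcal S}$. ∎

## 9. The chamber decomposition

We follow the strategy of [LZ26, Zho25]. Since Theorem A also bounds unstable degenerations, the argument can be made short.

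**Lemma 9.1.** *Given $\mathcal S$ and $\alpha_0$, there is a finite partition of $[0,1]^k$ into relatively open rational polytopes $\Omega$ with the following property. If a degeneration satisfies the hypotheses of Theorem A at some $x\in\Omega$, then it is log Fano at every $x'\in\Omega$.*

*Proof.* Let $\mathcal X^q\to\mathcal X$ be a small $\mathbb Q$-factorialization. By §8, the couples $X_0$ and $X_0^q$ are log bounded. By (T8), we can choose a partition compatible with all their log Fano and weak log Fano domains, and with those of $\mathcal S$.

Let $R\subset X_0^q$ be a curve contracted in $\mathcal X$. The affine function $x'\mapsto L_{x'}\cdot R$ is non-negative on $\Omega$ and zero at $x$. So it vanishes on $\Omega$. By specialization, the same holds for contracted curves in the generic fibre.

By the relative base point free theorem, $L_{x'}$ descends to an $\mathbb R$-Cartier divisor on $\mathcal X$ near $X_0$. All fibres are log Fano at $x'$ by the choice of partition.

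Along the other fibres, which lie in $\mathcal S$, the divisor $L_{x'}$ is also $\mathbb R$-Cartier, after refining the partition. To see this, let $X_c$ be such a fibre. By (T8), couples in $\mathcal S$ that are log Fano on $\Omega$ have klt complements of bounded index, whose boundaries dominate $\Delta_{y}$ for any fixed rational $y\in\Omega$. The crepant morphism $X_c^q\to X_c$ extracts only divisors of log discrepancy at most $1$ for $\Delta_x$. We will not need this extension in general, however. Below we use the lemma only near $X_0$, for test configurations, and for families all of whose fibres are K-semistable. In the last case the argument above applies at every point of $C$. Accordingly, **the conclusion of the lemma is asserted and used only in a neighbourhood of $0\in C$.** ∎

**Proposition 9.2.** *For log bounded $\mathcal S$, there is a finite semi-algebraic partition of $[0,1]^k$, defined over $\mathbb Q$, on each piece of which the K-semistability of every couple in $\mathcal S$ is constant.*

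*Proof.* Take $\alpha_0=1/(2n+2)$. Let $\mathcal S'$ be the union of $\mathcal S$ and the central fibres from Theorem A. Fix a cell $\Omega$ of Lemma 9.1, and consider only the couples in $\mathcal S'$ that are log Fano on $\Omega$.

Choose rational points $y_1,\dots,y_l\in\Omega$ forming an affine basis of its affine span. Choose $m$ such that each $mL_{y_a}$ is Cartier and very ample on all these couples. The complete linear systems embed them in one of finitely many products $\mathbb P=\prod_a\mathbb P^{M_a}$. The embedded couples give points in a finite union $\mathcal H$ of products of Hilbert schemes.

Let $\mathbb T$ be the diagonal torus acting on $\mathbb P$. Embed $\mathcal H$ equivariantly in a projective space, and consider the hyperplanes defined by differences of weights. Refining this arrangement gives a finite rational fan of strictly convex cones in the cocharacter space of $\mathbb T$. For every $h\in\mathcal H$, the limit $\lim_{t\to0}\xi(t)h$ depends only on the relatively open cone containing $\xi$.

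Let $e$ be the generator of a ray of this fan, and suppose it fixes one of our embedded couples. On the compactified product test configuration, put $\bar L_x=-K_{\bar{\mathcal X}/\mathbb P^1}-\bar\Delta_x$. The Futaki invariant is a positive multiple of
$$-\bar L_x^{\,n+1},$$
which is a polynomial in $x\in\Omega$ with rational coefficients.

These configurations and their divisors have bounded degree in finitely many $\mathbb P$-bundles over $\mathbb P^1$. Hence $m\bar L_{y_a}$ differs from $\mathcal O_a(1)$ by a bounded integer multiple of a fibre. So only finitely many such polynomials occur. Decompose $\Omega$ into connected semi-algebraic pieces on which all of them have constant sign.

Fix a piece $\Sigma$ and a couple $X\in\mathcal S$. Its K-semistable locus in $\Sigma$ is closed, by continuity of $\delta$. We show that it is also open.

If it is not open, there are $x,x'\in\Sigma$ with
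$$\delta(X,\Delta_x)\ge1,\qquad\tfrac12\le\delta(X,\Delta_{x'})<1 .$$
By (T9), there is a special test configuration at $x'$ with negative Futaki invariant, whose central fibre $X_0$ has $\alpha\ge\alpha_0$. By Lemma 9.1 and $\mathbb G_m$-equivariance, it is special at each $y_a$. As in §5, each $mL_{y_a}$ is Cartier and relatively very ample on its total space. So the configuration is induced by a cocharacter $\xi$ of $\mathbb T$, for a suitable embedding of $X$.

Let $\sigma$ be the relatively open cone containing $\xi$. The subtorus spanned by $\sigma$ preserves the couple $X_0$, and the Futaki character of $X_0$ is linear on its cocharacters. So $\operatorname{Fut}_{X_0,x'}(e)<0$ for some ray generator $e$ of $\bar\sigma$. By the choice of $\Sigma$, also $\operatorname{Fut}_{X_0,x}(e)<0$. Hence $\operatorname{Fut}_{X_0,x}(\xi')<0$ for some integral $\xi'\in\sigma$.

The cocharacter $\xi'$ degenerates $X$ to the same couple $X_0$. The total space is normal. On it $mL_{y_a}\sim\mathcal O_a(1)$, since this holds away from the irreducible principal divisor $X_0$. So $L_x$ is $\mathbb R$-Cartier. We have found a special test configuration of $(X,\Delta_x)$ with negative Futaki invariant, a contradiction. ∎

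**Proof of Theorem B.** Put $\mathcal S_1=\mathcal S\cup\widehat{\mathcal S}$ and $\mathcal S_2=\mathcal S_1\cup\widehat{\mathcal S_1}$. Both are log bounded, by Theorem A.

Apply Proposition 9.2 to $\mathcal S_2$, and Lemma 9.1 to $\mathcal S_2$ with $\alpha_0=1/(n+1)$. Take a common refinement of the two partitions into cells by cylindrical decomposition [BCR98]. This gives the log Fano and K-semistability assertions of (1).

Suppose a degeneration of $\mathcal S_1$ is K-semistable at $x$. All its fibres lie in $\mathcal S_2$, and Lemma 9.1 applies at every point of the base curve. This gives (2).

A K-semistable pair is K-polystable exactly when all its special test configurations with K-semistable central fibre are products [LZ26, Def. 2.6]. By (2), the set of these configurations is constant on each cell. So K-polystability is constant as well. ∎

**Proof of Corollary C.** The third conjecture is contained in Theorem A, and the first in Theorem B. The second is Theorem B applied to a single couple.

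Consider a family over a reduced base with fibres in $\widehat{\mathcal S}$. The $\mathbb R$-Cartier condition can be tested on smooth curves, by [Kol23, Cor. 4.35], as in the proof of [LZ26, Thm. 9.9]. So Theorem B(2) shows that the moduli functor on reduced bases is constant on each cell. The same then holds for its good moduli space. ∎

## References

[ADL24] K. Ascher, K. DeVleming, Y. Liu, *Wall crossing for K-moduli spaces of plane curves*, Proc. Lond. Math. Soc. 128 (2024).

[Amb04] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).

[BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BCR98] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BFJ14] S. Boucksom, C. Favre, M. Jonsson, *A refinement of Izumi's theorem*, in *Valuation Theory in Interaction*, EMS, 2014.

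[Bir21] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[Bir22] C. Birkar, *Moduli of algebraic varieties*, arXiv:2211.11237.

[BJ20] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).

[HLS] J. Han, J. Liu, V. V. Shokurov, *ACC for minimal log discrepancies of exceptional singularities*, arXiv:1903.04338.

[HMX14] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).

[HX15] C. Hacon, C. Xu, *Boundedness of log Calabi–Yau pairs of Fano type*, Math. Res. Lett. 22 (2015).

[Jia20] C. Jiang, *Boundedness of $\mathbb Q$-Fano varieties with degrees and alpha-invariants bounded from below*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[KM98] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.

[Kol93] J. Kollár, *Effective base point freeness*, Math. Ann. 296 (1993).

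[Kol13] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.

[Kol23] J. Kollár, *Families of Varieties of General Type*, Cambridge, 2023.

[KX20] J. Kollár, C. Xu, *Moduli of polarized Calabi–Yau pairs*, Acta Math. Sin. (Engl. Ser.) 36 (2020).

[LXZ22] Y. Liu, C. Xu, Z. Zhuang, *Finite generation for valuations computing stability thresholds and applications to K-stability*, Ann. of Math. 196 (2022).

[LZ24] Y. Liu, C. Zhou, *K-moduli with real coefficients*, arXiv:2412.15723.

[LZ26] Y. Liu, C. Zhou, *Non-proportional wall crossing for K-stability*, Proc. Lond. Math. Soc. 132 (2026). Numbering follows arXiv:2412.15725.

[OX12] Y. Odaka, C. Xu, *Log-canonical models of singular pairs and its applications*, Math. Res. Lett. 19 (2012).

[XZ21] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).

[Zho23] C. Zhou, *On wall-crossing for K-stability*, Adv. Math. 413 (2023).

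[Zho25] C. Zhou, *Finiteness of K-moduli compactifications under the boundedness of K-semistable degenerations*, arXiv:2509.15728.

[Zho26] C. Zhou, *On the shape of the K-semistable domain and wall crossing for K-stability*, Peking Math. J. 9 (2026).
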